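\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\adeg}{\widehat{\deg}}
\title{Faltings height, dualizing sheaf and involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Consider a stable curve $X$ of genus $g\ge2$, with smooth generic fiber, over $S=\operatorname{Spec}(O_K)$, where $K$ is a number field. At each infinite place, give the holomorphic $1$-forms the metric $\frac{\sqrt{-1}}2\int\alpha\wedge\bar\beta$, and give $\omega_{X/S}$ the quotient metric $\Phi_{can}$. Put
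\[
\omega^2(X)=\frac{(\widehat c_1(\omega_{X/S},\Phi_{can})^2)}{[K:\QQ]},\qquad
h(X)=\operatorname{Height}_{Fal}(J(X_K)),
\]
with the normalizations of \cite{Mo1}. Refining an inequality of Bost \cite{Bo}, Moriwaki \cite[Corollary~2.3]{Mo1} proved that $\omega^2(X)>\frac{4(g-1)}g\,h(X)$.

For a curve $C$ of genus $g$, let $\gamma(C)$ be the minimum of $(g-1)/6$ and the genera of all quotients of $C$ by an involution. With $\gamma=\gamma(X_{\bar K})$, we will show that
\begin{equation}\label{main}
\omega^2(X)>\frac{4(g-1)}{g-\gamma}\,\bigl(h(X)-3\gamma\log g\bigr)
\end{equation}
(cf.\ Theorem~\ref{arith}). For hyperelliptic curves $\gamma=0$, and this is Moriwaki's inequality. For every other curve it is stronger as soon as $h(X)>3g\log g$. The coefficient equals $24(g-1)/(5g+1)$ unless the curve is a double cover of a curve of genus less than $(g-1)/6$.

The coefficient is best possible for every $g$ and every value of $\gamma$, except perhaps when $g\equiv2\pmod3$ and $\gamma=(g-1)/6$ (cf.\ Theorem~\ref{sharp}). In particular, this determines the best coefficient for non-hyperelliptic curves in every genus other than $5$. We do not settle the exceptional case, and we cannot remove the term $3\gamma\log g$ in general (cf.\ Remark~\ref{error}).

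The number $4(g-1)/g$ comes from the slope inequality of Cornalba--Harris \cite{CH} and Xiao \cite{Xi}. We know of no larger coefficient in the literature over number fields; see \cite{Bo,Zh2} for the approach by stability. For fibered complex surfaces, larger slopes were found by Konno in small genus \cite{Ko1} and for trigonal fibers \cite{Ko2}. Stankova-Frenkel \cite{St} obtained $24(g-1)/(5g+1)$ for stable trigonal families. Cornalba and Stoppino \cite{CS} obtained $4(g-1)/(g-p)$ for double covers of genus $p$ fibrations when $g\ge4p+1$. Lu and Zuo \cite{LZ1,LZ2} gave bounds increasing with the gonality, among them the slope $4$ for non-hyperelliptic fibers of genus at least $16$. We take from them the idea of averaging Xiao's inequality with an estimate for the second multiplication map. Our argument also gives the slope $4(g-1)/(g-\gamma)$ for all fibered surfaces (cf.\ Corollary~\ref{geom}).

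In \S1, we prove an inequality between weights which holds for every filtration of the holomorphic forms on a non-hyperelliptic curve. In \S2, we apply it to the Harder--Narasimhan filtration of $H^0(X,\omega_{X/S})$, using an estimate at the infinite places which is uniform on the moduli space. The examples showing sharpness are in \S3.

\section{Weights on the canonical ring}

In this section, $C$ is a smooth projective non-hyperelliptic curve of genus $g\ge3$ over an algebraically closed field $\Bbbk$ of characteristic zero. The classical theorems on curves that we use are in \cite{ACGH}. We write
\[
n=g-1,\qquad V_N=H^0(C,\omega_C^N),\qquad V=V_1 .
\]
Fix a basis $e_1,\dots,e_g$ of $V$ with real weights $\mu_1\ge\dots\ge\mu_g$. The weight of a monomial is the sum of the weights of its factors. By Noether's theorem, the monomials of degree $N$ span $V_N$. Let $F^TV_N$ be the span of those of weight at least $T$, and let $w_N$ be the largest total weight of a monomial basis of $V_N$. Thus $w_1=\sum\mu_i$, and for non-negative weights
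\begin{equation}\label{integral}
w_N=\int_0^\infty\dim F^TV_N\,dT .
\end{equation}
If $P$ is spanned by part of the basis, we define $w(P^2)$ in the same way, using the quadratic monomials in that part.

For integral weights, put $\cV=\bigoplus\OO_{\PP^1}(\mu_i)$ and identify it with $V\otimes\OO$ over $\mathbb A^1$. The image $\cV_N$ of $\Sym^N\cV$ in $V_N\otimes\Bbbk(\PP^1)$ is a vector bundle of degree $w_N$. Let $\cC\subset\PP(\cV)$ be the closure of $C\times\mathbb A^1$, and let $M=\OO_{\cC}(1)$. For large $N$, the direct image of $M^N$ is $\cV_N$. Hence the Chow weight
\[
w_\infty=\lim_{N\to\infty}2w_N/N^2
\]
exists and equals $(M^2)$. The functions $w_N/N^2$ of the weights are homogeneous and uniformly Lipschitz, so $w_\infty$ is defined and continuous for all real weights.

\begin{theorem}\label{weights}
Put $A=(g-2)/\gamma(C)$ and $R=gA-5g+6$. For every weighted basis of $V$,
\[
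w_2+\frac R{4n}\,w_\infty\ge(A+1)\,w_1 .
\]
\end{theorem}

\begin{proof}
We may assume that the weights are integers. Adding $t$ to all weights adds $gt$, $6nt$ and $4nt$ to $w_1$, $w_2$ and $w_\infty$. Since $6n+R=g(A+1)$, this does not affect the assertion. The smallest possible values of $A$ and $R$ are
\[
A_0=6-\frac6n,\qquad R_0=n+1-\frac6n=\frac{(g-3)(g+2)}n .
\]
For a linear system $P$, let $d(P)$ be the degree of its moving part. Put
\[
W_k=\langle e_1,\dots,e_k\rangle,\qquad d_k=d(W_k),\qquad\delta_k=\mu_k-\mu_{k+1}.
\]
Four lemmas are needed. The first is due to Mumford \cite{Mu} and Xiao \cite{Xi}.

\begin{lemma}\label{xiao}
Let $I\subset\{1,\dots,g\}$ contain $1$ and $g$. For $k<g$, put $b_k=d_i+d_j$, where $i\le k<j$ are consecutive elements of $I$. If $\mu_g=0$, then $w_\infty\ge\sum_{k<g}b_k\delta_k$. Moreover, $gw_\infty\ge4nw_1$.
\end{lemma}

\begin{proof}
Pass to a smooth model of $\cC$ on which the image $M_k$ of $\bigoplus_{i\le k}\OO(\mu_i)$ in $M$ is invertible for all $k$. Let $F$ be a fiber. The class $N_k=M_k-\mu_kF$ is nef and has degree $d_k$ on $F$. For $i<j$, the class $N_j-N_i-(\mu_i-\mu_j)F$ is effective. Hence
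\[
(N_j^2)-(N_i^2)\ge(d_i+d_j)(\mu_i-\mu_j).
\]
Summing along $I$ gives the first claim. For $I=\{1,\dots,g\}$, Clifford's theorem gives $b_k\ge4k-2$. For $I=\{1,g\}$ we have $b_k=2n$. Adding $n$ times the first bound to the second gives the last claim.
\end{proof}

As $R=R_0+g(A-A_0)$, the theorem holds for any curve which satisfies
\begin{equation}\label{top}
w_2+\frac{R_0}{4n}\,w_\infty\ge\Bigl(7-\frac6n\Bigr)w_1 .
\end{equation}

\begin{lemma}\label{prod}
Let $Y$ be a smooth projective curve of genus $p$, and let $P\subset\Bbbk(Y)$ be a subspace of dimension $r\ge1$.
\begin{enumerate}
\item Let $Q\ne0$ be a finite-dimensional $\Bbbk$-subspace of a $\Bbbk(Y)$-vector space. Then $\dim PQ\ge r+\dim Q-1$. If $Q$ lies in no $\Bbbk(Y)$-line, then $\dim PQ\ge2r+\dim Q-2$.
\item We have $d(P)\ge\min(2r-2,\,r-1+p)$.
\item If $P$ defines a birational map, then $\dim P^2\ge\min(3r-3,\,2r-1+p)$. If also $r>p$ and $0\ne Q\subset H^0(Y,\omega_Y)$, then $\dim PQ\ge r+2\dim Q-2$.
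\end{enumerate}
\end{lemma}

\begin{proof}
The first part of (1) is Hopf's theorem on bilinear maps without zero divisors. For the second part, apply it to the intersection of $Q$ with a line that meets $Q$ non-trivially, and to the image of $Q$ modulo that line. Part (2) follows from Clifford's theorem and Riemann--Roch.

For (3), let $D$ be a general member of the moving part of $P$. Any $r-1$ of its points impose independent conditions on $P$. Let $Q\neq0$ be a linear system, and let $\beta$ be the dimension of its restriction to $D$. Choose $\beta$ points of $D$ imposing independent conditions on $Q$, and then $\min(r-2,\,d(P)-\beta)$ further points of $D$.

Some element of $P$ vanishes at the further points and at none of the first $\beta$ points. Some element of $Q$ vanishes nowhere on $D$. So all the chosen points impose independent conditions on $PQ$. The product of $Q$ with an equation of $D$ vanishes on $D$, whence
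\[
\dim PQ\ge\dim Q+\min\bigl(d(P),\,r+\beta-2\bigr).
\]
For $Q=P$ we have $\beta=r-1$. For $Q\subset H^0(\omega_Y)$ and $r>p$ we have $d(P)\ge r-1+p\ge2p$, so $\beta=\dim Q$. Both claims follow from (2).
\end{proof}

Let $f_1=1,f_2,\dots,f_r$ be linearly independent rational functions on a curve. Put $P_k=\langle f_1,\dots,f_k\rangle$ and $q_k=\dim P_k^2$. Order the monomials $f_if_j$ with $i\le j$ first by $j$ and then by $i$. Select those which are not in the span of their predecessors. Let $a_k$ be the total number of factors of index at most $k$ in the selected monomials. For weights $\nu_1\ge\dots\ge\nu_r\ge\nu_{r+1}=0$, we then have
\[
w(P_r^2)\ge\sum_{k\le r}a_k(\nu_k-\nu_{k+1}),\qquad a_r=2q_r .
\]

\begin{lemma}\label{greedy}
\begin{enumerate}
\item For $0\le j\le r-k$, we have $a_k\ge q_k+q_{k+j}-j(j+1)/2$.
\item If $f_j\notin\Bbbk(P_{j-1})$, then $f_if_j$ is selected for all $i<j$.
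\item If the field $\Bbbk(P_r)$ has positive genus, then $a_k\ge4k$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Of the $q_{k+j}$ selected monomials in $f_1,\dots,f_{k+j}$, exactly $q_k$ have two factors of index at most $k$, and at most $j(j+1)/2$ have none. This proves (1). A relation contradicting (2) would express $f_j$ rationally in the earlier functions.

For (3), note that (2) applies to $j=2$ and to some later $j$, so $a_1\ge4$. If $k\ge2$ and $\Bbbk(P_k)\ne\Bbbk(P_r)$, then $a_k\ge2(2k-1)+k\ge4k$ by (2). If $\Bbbk(P_k)=\Bbbk(P_r)$, then $k\ge3$, and $q_k\ge2k$ by Lemma~\ref{prod}(3).
\end{proof}

The next proof combines Bogomolov's inequality for a kernel bundle, as in \cite{Mo1,Mo2}, with the Hodge index theorem, as in \cite{St}.

\begin{lemma}\label{trig}
If $C$ is trigonal, then \eqref{top} holds.
\end{lemma}

\begin{proof}
Let $\pi:C\to\PP^1$ have degree $3$, and let $E_0\subset\pi_*\omega_C$ be the subbundle generated by $V$. It has rank $2$ and degree $g-2$, and $\PP(E_0)$ maps birationally onto a surface $\Sigma\supset C$ of minimal degree in $\PP(V)$. The coordinate ring of $\Sigma$ is Cohen--Macaulay, and its Artinian reduction has Hilbert function $(1,g-3)$. Its quadratic part has dimension $3g-3$, so it is $V_2$.

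Choose a smooth projective model $\mathcal Y\to\PP^1$ of $\PP^1\times\mathbb A^1$ on which $E_0$ extends to a locally free quotient $E$ of $\cV$. Write $c_i=c_i(E)$. The kernel $\mathcal N$ of $\cV\to E$ restricts to $\OO(-1)^{g-2}$ on a general fiber, and this is semistable. Therefore Bogomolov's inequality $c_1(\mathcal N)^2\ge2(g-2)\operatorname{ch}_2(\mathcal N)$ holds (cf.\ \cite{Mo2}). It reads
\begin{equation}\label{t1}
nc_1^2-2(g-2)c_2\ge2(g-2)w_1 .
\end{equation}

Next take a smooth model of $\cC$ which maps to $\PP(E)$, and let $\pi$ also denote its map of degree $3$ to $\mathcal Y$. Since $M$ is a quotient of $\pi^*E$, we have $(M\cdot\pi^*c_1)=w_\infty+3c_2$. The class $3(g-2)M-2n\pi^*c_1$ has degree zero on the fibers, so its square is not positive. This gives
\begin{equation}\label{t2}
\frac{(g-2)(g+2)}{4n}\,w_\infty\ge nc_1^2-3(g-2)c_2 .
\end{equation}

Finally, we claim that
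\begin{equation}\label{t3}
w_2\ge3w_1+c_1^2-c_2 .
\end{equation}
We may shift the weights so that all $\mu_i\ge1$. Then $\OO(1)$ is very ample on $\PP(\cV)$, and the closure of $\Sigma\times\mathbb A^1$ is a threefold of degree $c_1^2-c_2$. Three general sections $s_1,s_2,s_3$ of $\cV$ cut it in that many points. These lie over distinct points of $\mathbb A^1$, because pairs of distinct points in one fiber form a $5$-dimensional family and each pair imposes $6$ conditions.

The map $\cV^{\oplus3}\to\cV_2$ given by multiplication with the $s_i$ is generically surjective, by the Hilbert function above. It fails to be surjective at each of these $c_1^2-c_2$ points. The $s_i$ span a space of dimension at least $2$ in every fiber of $\cV$. So their Koszul relations form a trivial subbundle of rank $3$, which must be the whole kernel. Thus the image has degree $3w_1$, and \eqref{t3} follows.

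By \eqref{t3}, \eqref{t2} and \eqref{t1},
\[
w_2-3w_1+\frac{R_0}{4n}w_\infty
\ge\frac{2g-5}{n(g-2)}\bigl(nc_1^2-2(g-2)c_2\bigr)
\ge\Bigl(4-\frac6n\Bigr)w_1 .\qedhere
\]
\end{proof}

We return to Theorem~\ref{weights}. We may now assume that $C$ is not trigonal, so that $g\ge5$. Normalize $\mu_g=0$, so that $w_1=\sum k\delta_k$. It suffices to compare the coefficients of each $\delta_k$, $1\le k\le n$, in lower bounds for $w_2$ and $w_\infty$.

Divide by $e_1$ to regard $V$ as a subspace of $\cK=\Bbbk(C)$. Let $m\ge2$ be the largest index for which $\cK_0=\Bbbk(W_m)$ differs from $\cK$. Let $Y$ be the curve with function field $\cK_0$, let $p$ be its genus, and put $c=[\cK:\cK_0]$ and $U=V\cap\cK_0$.

Replacing $e_k$ by an element of $e_k+W_{k-1}$ changes no filtration. So we may assume that $U$ is spanned by part of the basis. List this part as $u_1,u_2,\dots$ and the rest as $v_1,v_2,\dots$, both in the original order. Put $U_x=\langle u_1,\dots,u_x\rangle$. The basis of $W_k$ consists of $x_k$ of the $u$'s and $y_k$ of the $v$'s.

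Form the numbers $q_k$ and $a_k$ for $e_1,\dots,e_g$. Then $w_2\ge\sum a_k\delta_k$, and
\begin{equation}\label{ak}
\begin{aligned}
a_k&\ge5k-1&&\text{if }k\le m\text{ and }k<n,\\
a_k&\ge6k-3&&\text{if }m<k<n,\\
a_n&\ge6n-4&&\text{if }m<n,\\
a_n&\ge6n-3&&\text{if }m<n\text{ and }g\ge7 .
\end{aligned}
\end{equation}
Indeed, Lemma~\ref{prod} gives $q_k\ge2k-1$ for all $k$, and $q_k\ge3k-3$ for $k>m$. If $k<m$, the selected monomials in $W_m^2$ contribute at least $4k-1$ to $a_k$, and the $e_ie_{m+1}$ contribute $k$. For $m\le k<n$ use Lemma~\ref{greedy}(1) with $j=2$, and for $k=n$ use it with $j=1$.

If $g\ge7$, the ideal of $C$ is generated by quadrics, by Petri's theorem. If the point $e_1=\dots=e_n=0$ is not on $C$, then $e_g^2$ is not selected, and $a_n=q_n+q_g\ge6n-3$. If it is on $C$, the differentials of the quadrics span the conormal space there. Then $q_n=q_g-2$, and again $a_n\ge6n-3$.

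We will improve the first few $a_k$ by the following remark.
\begin{itemize}
\item[$(*)$] Suppose that $w(W_l^2)\ge\sum_{k<l}a'_k\delta_k$ for the weights $\mu_i-\mu_l$. Then we may replace $a_k$ by $a_k'$ for all $k<l$.
\end{itemize}
This holds because the selected monomials outside $W_l^2$ complete any basis of $W_l^2$ to a basis of $V_2$.

A \emph{staircase} is a sequence of cells $(x,y)$ which starts at $(1,1)$ and raises one coordinate by $1$ at each step. We call $x$ the column and $y$ the row. Give the cell $(x,y)$ the weight of $u_xv_y$. The cells of weight at least $T$ form an initial segment. If this segment ends at $(x,y)$, it has $x+y-1$ cells, and all $u_iv_j$ with $i\le x$ and $j\le y$ lie in $F^TV_2$.

For $j=3$ or $j=5\le n$, write $R_0=(n-j)+(j+1-6/n)$. Apply Lemma~\ref{xiao} with a set $I$ to the first part of $R_0w_\infty$, and with $\{1,g\}$ to the second part. The coefficient of $\delta_k$ in the difference of the two sides of \eqref{top} is then at least
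\begin{align*}
\Theta_k&=a_k-5k+1+\Bigl(1-\frac3n\Bigr)\Bigl(\frac{b_k}4-2k+1\Bigr)&&(j=3),\\
\Psi_k&=a_k-6k+3+\Bigl(1-\frac5n\Bigr)\Bigl(\frac{b_k}4-k\Bigr)+\frac{k-3}n&&(j=5).
\end{align*}
By \eqref{ak},
\begin{equation}\label{late}
\Psi_k\ge0\qquad\text{if }n\ge6,\ k>m\text{ and }b_k\ge\min(4k,\,4n-4).
\end{equation}

There are three cases. In case (a), $d_k\ge4(k-1)$ for all $k\le m$. If this fails, then $c\le3$, and so $p\ge1$. Cases (b) and (c) are the remaining possibilities $c=3$ and $c=2$.

\medskip
\noindent\textbf{(a)} Here $2m\le n+2$. Suppose first that $2m\le n$, and take
\[
I=\{1,\dots,m\}\cup\{2m,\dots,n-1\}\cup\{g\}.
\]
A line bundle of Clifford index $1$ is a $g^1_3$, the residual of a $g^1_3$, or the $g^2_5$ of a plane quintic. Hence $d_k\ge2k$ for $4\le k\le n-1$. Therefore
\[
b_k\ge8\min(k,m)-4\ \text{ for all }k,\qquad
b_k\ge4k+2\ \text{ for }2m\le k<n,\qquad b_n\ge4n-4 .
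\]
If $n\le6m-6$, these bounds and \eqref{ak} give $\Theta_k\ge0$ for $k\le m$ and for $k=n$. They also give
\begin{align*}
\Theta_k&\ge2m-2-k+\frac{k-m}{m-1}\ge0&&(m<k<2m),\\
\Theta_k&\ge\frac{6k-9}{2n}-\frac12>0&&(2m\le k<n).
\end{align*}
If $n>6m-6$, then $n\ge7$ and $n\ge4m-2$. So $\Psi_k\ge1-(4k-2)/n\ge0$ for $k\le m$, and \eqref{late} applies for $k>m$.

Now suppose that $\kappa=2n-4(m-1)$ is $0$ or $2$. Take $j=3$ and $I=\{1,\dots,m,g\}$, but use $\{1,m,g\}$ in place of $\{1,g\}$. Since $d_m\ge2n-\kappa$, it suffices to have
\begin{align}
a_k&\ge5k-1+\kappa\,\frac{2n-3}{2n^2}&&(k<m),\label{a1}\\
a_k+R_0-\Bigl(7-\frac6n\Bigr)k&\ge\kappa\,\frac{n+1}{4n}&&(k\ge m).\label{a2}
\end{align}
By \eqref{ak}, the left side of \eqref{a2} is at least $n-k-3+6(k-1)/n$ for $k>m$. For $k=m$, it is at least $1$ if $\kappa=0$, and at least $2-3/n$ if $\kappa=2$. This settles $\kappa=0$.

Let $\kappa=2$, so that $n=2m-1\ge5$. The same estimates prove \eqref{a2} for $k=m$ and for $k\ge m+2$. We claim that we can arrange
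\begin{equation}\label{trade}
a_k\ge5k-\tfrac23\quad(k<m),\qquad a_m\ge5m-1,\qquad a_{m+1}\ge\tfrac{17}3m+2 .
\end{equation}
If $p\ge1$, Lemma~\ref{greedy}(2),(3) give $a_k\ge5k$ for $k\le m$, which is enough. If $p=0$, then $c\ge4$. Hence $4(\dim U-1)\le2n$, so $U=W_m$. Apply Lemma~\ref{prod}(1) in $\cK/\cK_0$ along the staircase $(1,1),(1,2),(2,2),\dots,(m,2)$, and add the selected basis of $W_m^2$. By \eqref{integral}, we obtain $(*)$ for $l=m+2$ with
\[
a'_k=5k\quad(k<m),\qquad a'_m=5m-1,\qquad a'_{m+1}=5m .
\]
The average $\frac23a_k+\frac13a_k'$ satisfies \eqref{trade}.

Now \eqref{a1} follows from $(n-3)^2\ge0$. For $k=m+1$, the difference of the two sides of \eqref{a2} is at least $(2n-3)(n-5)/(6n)\ge0$. This proves \eqref{top} in case (a).

\medskip
\noindent\textbf{(b)} Here $d(U_x)\ge3x$ for $x\ge2$, so $\dim U\le2n/3$. Since (a) fails, $m\ge5$ and $n\ge8$. Let $l$ be the least $k>m$ with $x_k\le2y_k+1$; the index $k=g$ satisfies this condition. Put $(r,s)=(x_l,y_l)$. Then $e_l=v_s$, $s\ge2$ and $2s\le r\le2s+1$. For $i<s$, the element $v_i$ is preceded by at least $2i+2$ of the $u$'s.

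Let $\Gamma$ be the staircase from $(1,1)$ to $(r,s)$ which leaves row $y$ in column $2y+2$, for $y<s$. Let $\Delta$ be the staircase $(1,1),(1,2),(2,2),\dots,(s,s)$, where now the cell $(i,j)$ has the weight of $v_iv_j$. We claim that, for every $T$, the image of $F^T(W_l^2)$ in $\cK/\cK_0$ has dimension at least the number of cells of weight at least $T$ in $\Gamma$ and $\Delta$ together.

If $\Delta$ has no such cell, this is Lemma~\ref{prod}(1). Otherwise, let $(i,j)$ be its last such cell. The element $u_{2j}$ precedes $v_i$, so the cell $(2j,j)$ of $\Gamma$ has weight at least $T$. Thus the last such cell $(x,y)$ of $\Gamma$ has $x\ge2j$ and $y\ge j$. There are two possibilities.

If $v_1,\dots,v_y$ lie in no $\cK_0$-line of $\cK/\cK_0$, Lemma~\ref{prod}(1) gives dimension at least
\[
2x+y-2\ge(x+y-1)+(i+j-1).
\]
Otherwise $v_a\equiv f_av_1\pmod{\cK_0}$ for $a\le y$, with $f_a\in\cK_0$ linearly independent over $\Bbbk$. The products $u_av_b$ with $a\le x$ and $b\le y$ give dimension at least $x+y-1$ in $(\cK_0+\cK_0v_1)/\cK_0$. The elements $1,v_1,v_1^2$ form a basis of $\cK$ over $\cK_0$, and $v_av_b\equiv f_af_bv_1^2$ modulo $\cK_0+\cK_0v_1$. So the products $v_av_b$ with $a\le i$ and $b\le j$ give $i+j-1$ further dimensions. This proves the claim.

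Let $k<l$ and $(x,y)=(x_k,y_k)$, so that $y<s$. At least $x+\lfloor x/2\rfloor-1$ cells of $\Gamma$ have column at most $x$. If $y\ge1$, then $3y+1$ cells of $\Gamma$ have row at most $y$, and $4y-1$ coordinates of cells of $\Delta$ are at most $y$. By Lemma~\ref{greedy}(3), the subspace $U_r^2\subset\cK_0$ contributes at least $4x$. So \eqref{integral} and $(*)$ allow us to take
\[
a_k\ge\tfrac{11}2x+7y-\tfrac32 .
\]
Choose $I=\{1,\dots,g\}$. Then $b_k\ge6x$, and
\[
\Psi_k\ge\frac32-\frac{3x/2+3}n\ge\frac12-\frac3n>0 .
\]
For $k\ge l$ we use \eqref{late}, since $d_k\ge2k-1$ for $2\le k\le n$. This proves \eqref{top} in case (b).

\medskip
\noindent\textbf{(c)} Here we prove the inequality of the theorem directly. Note that $Ap\ge g-2$. Since (a) fails, Lemma~\ref{prod}(2) gives $m\ge p+2$.

Write $V=V^+\oplus V^-$ for the eigenspaces of the involution, so that $V^+=H^0(Y,\omega_Y)$. As $\dim U>p$, the space $U$ meets $V^-$ non-trivially. Therefore $U=V^-$, and its dimension is $r=g-p$. Let $z\le m$ be the least $x\ge p+2$ for which $U_x$ is birational on $Y$. Then
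\begin{equation}\label{cd}
d(U_x)\ge4(x-1)\quad(x<z),\qquad d(U_x)\ge2(x-1+p)\quad(x\ge z).
\end{equation}
In particular $d(U)=2n$. The spaces $U^2$ and $UV^+$ lie in different eigenspaces of $V_2$. By Lemma~\ref{prod}(3), their dimensions are at least $2r-1+p$ and $r+2p-2$. These numbers add up to $3g-3$, so they are the exact dimensions.

Let $\Gamma$ be the staircase from $(1,1)$ to $(r,p)$ which leaves row $y<p$ in column
\[
X(y)=\max\bigl(z,\;r-4(p-y)\bigr).
\]
Count twice each cell that is entered by raising the row. The segment ending at $(x,y)$ then counts $x+2y-2$. By Lemma~\ref{prod}(3), the products of $U_x$ with $v_1,\dots,v_y$ span at least that dimension in $V_2/U^2\simeq UV^+$. So $w_2$ is at least $w(U^2)$ plus the total weight of $\Gamma$, counted in this way. We bound $w(U^2)$ by Lemma~\ref{greedy}.

For $w_\infty$, write $R=n(A-5+3/n)+(A-2)$. For the first part, let $I$ consist of $g$ and the positions of all the $u$'s. For the second part, use $g$ and the positions of $u_1$ and $u_r$. Put $(x,y)=(x_k,y_k)$. The coefficient of $\delta_k$ in the resulting bound for $Rw_\infty/4n$ is $R$ if $x=r$. If $x<r$, it is
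\[
\Bigl(A-5+\frac3n\Bigr)\frac{b_k}4+\frac{A-2}2,\qquad\text{where }b_k\ge d(U_x)+d(U_{x+1}).
\]

Suppose that $x<z$. Then $k=x$ and $b_k\ge\max(4,\,8k-8)$. The coefficient in $w_2$ is at least $4k+k$. So the coefficient in the difference of the two sides of the theorem is at least
\[
1+\Bigl(1-\frac3n\Bigr)\Bigl(\frac{b_k}4-2k+1\Bigr)+(A-A_0)\Bigl(\frac{b_k}4+\frac12-k\Bigr)\ge0 .
\]

Suppose that $x\ge z$, and put $\xi=r-x$ and $\eta=p-y$. We measure how far our two coefficients fall short of their full values $6n$ and $R$. Since $6n+R=g(A+1)$, we need the total shortfall to be at most $(A+1)(\xi+\eta)$.

The shortfall due to the rows of $\Gamma$ is $0$ if $y=p$, and it is $g-2+p\le(A+1)p$ if $y=0$. Otherwise it is $r-X(y)+2\eta\le6\eta$. This is at most $(A+1)\eta$ when $n\ge6$. When $n\le5$, the condition $p\ge2$ forces $r=z=4$, so the shortfall is only $2\eta$.

The remaining shortfall is zero if $\xi=0$. Let $\xi\ge1$, and let $\zeta\le(\xi-1)/4$ be the number of $y'<p$ with $X(y')>x$. By Lemmas~\ref{prod}(3) and \ref{greedy}(1), $U^2$ falls short by at most $4\xi-1$. The columns of $\Gamma$ fall short by $\xi+2\zeta$. By \eqref{cd}, $b_k\ge4(n-\xi)+2$. So the remaining shortfall is at most
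\[
5\xi-1+2\zeta+\Bigl(A-5+\frac3n\Bigr)\Bigl(\xi-\frac12\Bigr)+\frac{A-2}2
=(A+1)\xi+2\zeta-\Bigl(1-\frac3n\Bigr)\Bigl(\xi-\frac12\Bigr).
\]
This is at most $(A+1)\xi$. That is clear if $\zeta=0$. If $\zeta>0$, then $\xi\ge5$, so $n\ge6$ and $1-3/n\ge1/2$. The proof of Theorem~\ref{weights} is complete.
\end{proof}

\section{The arithmetic inequality}

We use the notation of the introduction. Arithmetic degrees $\adeg$ and slopes of Hermitian vector bundles on $S$ are divided by $[K:\QQ]$. In particular, $V=H^0(X,\omega_{X/S})$ with its $L^2$-metric has degree $h(X)$.

\begin{theorem}\label{arith}
Let $X\to S$ be a stable curve of genus $g\ge2$ with smooth generic fiber, and put $\gamma=\gamma(X_{\bar K})$. Then
\[
\omega^2(X)>\frac{4(g-1)}{g-\gamma}\,\bigl(h(X)-3\gamma\log g\bigr).
\]
\end{theorem}

\begin{proof}
The case $\gamma=0$ is \cite[Corollary~2.3]{Mo1}, so assume that $X_{\bar K}$ is not hyperelliptic. Let $E_1\subset\dots\subset E_r=V$ be the Harder--Narasimhan filtration, with slopes $\nu_1>\dots>\nu_r$. Choose a basis of $V_K$ adapted to it, with these slopes as weights. Then $w_1=h(X)$. Every quotient of $E_i$ has slope at least $\nu_i$, and this remains true after extending $K$ (cf.\ \cite[\S1]{BC}).

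\begin{lemma}\label{chow}
We have $\omega^2(X)\ge w_\infty$.
\end{lemma}

\begin{proof}
Every algebraic point of $\PP(E_i)$ has height at least $\nu_i$. Fix $\varepsilon>0$. By Zhang's ampleness theorem \cite[Theorem~4.2 and Corollary~5.7]{Zh1}, there is a constant $c$ with the following property. For all $i$ and $N$, the space $\Sym^NE_{i,K}$ is spanned by integral sections of $\OO(N)$ whose sup norms are at most $\exp(c-N(\nu_i-\varepsilon))$.

Restriction to $X$ does not increase sup norms, by the definition of $\Phi_{can}$. Taking products, we see that $F^TV_N$ is spanned by integral sections of sup norm at most $\exp(rc+N\varepsilon-T)$. Give $H^0(X,\omega_{X/S}^N)$ the $L^2$-metrics for fixed smooth probability measures. Hadamard's inequality yields
\[
\adeg\,H^0(X,\omega_{X/S}^N)\ge w_N-(rc+N\varepsilon)\dim V_N .
\]
The sheaf $\omega_{X/S}$ is relatively ample, and $\Phi_{can}$ has positive curvature. By the arithmetic Hilbert--Samuel theorem \cite{GS,Zh1}, the left side is $N^2\omega^2(X)/2+o(N^2)$. Let $N\to\infty$ and then $\varepsilon\to0$.
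\end{proof}

Write $\omega=\omega_{X/S}$ and $\lambda(L)=\det R\Gamma(X,L)$. Deligne's pairing \cite{De} satisfies
\[
\langle\omega,\omega\rangle\simeq\bigl(\lambda(\omega^2)\otimes\lambda(\omega)^{-1}\bigr)\otimes\bigl(\lambda(\omega)\otimes\lambda(\OO_X)^{-1}\bigr)^{-1}.
\]
Duality trivializes the second factor. So we have an isomorphism over $O_K$,
\begin{equation}\label{deligne}
\langle\omega,\omega\rangle\simeq\det H^0(X,\omega^2)\otimes(\det V)^{-1}.
\end{equation}
With Deligne's metric for $\Phi_{can}$, the left side has degree $\omega^2(X)$. At each infinite place, we give $V_2$ the quotient metric of $V\otimes V$.

\begin{lemma}\label{infinite}
At each infinite place, a unit vector of the right side of \eqref{deligne} corresponds to an element $\tau$ with $\|\tau\|<1$.
\end{lemma}

\begin{proof}
Work on the Riemann surface $C$, and let $\omega_1,\dots,\omega_g$ be an orthonormal basis of $V$. Put $B=\frac{\sqrt{-1}}2\sum\omega_i\wedge\bar\omega_i$, and write
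\[
\vartheta=c_1(\omega,\Phi_{can})=\rho B/\pi .
\]
The function $\rho$ is smooth and positive. We have $\int B=g$ and $\int\vartheta=2n$.

Let $s\in V$ have a reduced divisor $D=P_1+\dots+P_{2n}$, and let $s'(P_i)\in\omega^2|_{P_i}$ be its derivatives. The section $s$ identifies $\langle\omega,\omega\rangle$ with
\[
\textstyle\bigotimes_i\omega|_{P_i}=\det(\omega^2|_D)\otimes\det(\omega|_D)^{-1}.
\]
Deligne's norm is the product norm multiplied by $\exp\int\log\|s\|\,\vartheta$. The isomorphism \eqref{deligne} is induced by the exact sequences
\[
0\to V\xrightarrow{s}V_2\to\omega^2|_D\to\CC\to0,\qquad
0\to\CC\xrightarrow{s}V\to\omega|_D\to V^*\to\CC\to0 .
\]
Use the basis $s'(P_i)$ of $\omega^2|_D$. The coordinates of $q\in V_2$ are then the residues of $q/s$, and the map to $\CC$ is their sum. The first sequence sends our unit vector to $c(s)\bigwedge_is'(P_i)$ for some scalar $c(s)$.

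In the second sequence, the map to $V^*$ comes from the bilinear form $\sum_ia(P_i)b(P_i)/s'(P_i)$ on $\omega|_D$. By the residue theorem, the image of $V$ is a maximal isotropic subspace. The sequence therefore gives the generator of $\det(\omega|_D)$ obtained from a basis of this subspace and a dual system. Its Gram determinant is $\pm1$, so its norm is $\prod\|s'(P_i)\|^{1/2}$. Hence
\begin{equation}\label{tau}
\log\|\tau\|=\log|c(s)|+\frac12\sum_i\log\|s'(P_i)\|+\int\log\|s\|\,\vartheta .
\end{equation}

The integral of $\|\det(\omega_j(x_i))\|^2$ over $C^g$ against $\prod B(x_i)$ is $g!$. So we can fix $x_1,\dots,x_g$ with $\|\det(\omega_j(x_i))\|^2\ge g!/g^g\ge e^{-n}$. Consider $3n$ linear forms on $V_2$: the evaluations at the $x_i$, and the residues of $q/s$ at all $P_i$ except one where $\|s'(P_i)\|$ is smallest. Their determinant has absolute value
\[
|c(s)|\cdot\|\det(\omega_j(x_i))\|\cdot\prod_i\|s(x_i)\| .
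\]
Evaluation at a point has norm $1$ on $V_2$. Hadamard's inequality and \eqref{tau} give
\begin{equation}\label{had}
\log\|\tau\|\le\frac n2-\sum_{i=1}^g\log\|s(x_i)\|-\frac{g-2}{2n}\sum_{i=1}^{2n}\log\|s'(P_i)\|+\int\log\|s\|\,\vartheta .
\end{equation}

We average over a standard complex Gaussian vector $s\in V$. Let $Z$ be a standard complex Gaussian variable, and put $\sigma=\mathbb E\log|Z|^2$. Then $\mathbb E(|Z|^2\log|Z|^2)=1+\sigma$. At every point $x$ we have $\mathbb E\log\|s(x)\|=\sigma/2$. Conditionally on $s(x)=0$, the variable $\|s'(x)\|^2$ is distributed as $\rho(x)|Z|^2$. The Kac--Rice formula and Jensen's inequality give
\[
\mathbb E\sum_i\log\|s'(P_i)\|=\frac12\int(\log\rho+1+\sigma)\,\vartheta
\ge n\Bigl(\log\frac{2\pi n}g+1+\sigma\Bigr).
\]
The terms in $\sigma$ cancel in the mean of \eqref{had}. Since $2\pi n/g>e$, we obtain
\[
\log\|\tau\|\le\frac n2-\frac{g-2}2\Bigl(1+\log\frac{2\pi n}g\Bigr)<\frac n2-(g-2)\le0 .\qedhere
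\]
\end{proof}

We can now finish the proof of Theorem~\ref{arith}. By \eqref{deligne} and Lemma~\ref{infinite},
\[
\omega^2(X)+h(X)>\adeg\,H^0(X,\omega^2).
\]
Bost and Chen \cite{BC} proved that Hermitian vector bundles on $S$ satisfy
\begin{equation}\label{bc}
\widehat\mu_{\max}(E\otimes E')\le\widehat\mu_{\max}(E)+\widehat\mu_{\max}(E')+\tfrac12\log\min(\operatorname{rk}E,\operatorname{rk}E').
\end{equation}
By duality, all quotients of $E_i\otimes E_j$ have slope at least $\nu_i+\nu_j-\frac12\log g$. The multiplication maps $E_i\otimes E_j\to H^0(X,\omega^2)$ are integral and do not increase norms. So $F^TV_2$ lies in the part of the Harder--Narasimhan filtration of $H^0(X,\omega^2)$ with slopes at least $T-\frac12\log g$. Therefore
\[
\omega^2(X)+h(X)>w_2-\frac{3n}2\log g .
\]
Add $R/4n$ times the inequality of Lemma~\ref{chow}, and apply Theorem~\ref{weights}. Since $4n+R=A(g-\gamma)$, we get
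\[
\omega^2(X)>\frac{4n}{g-\gamma}\Bigl(h(X)-\frac{3(g-1)}{2(g-2)}\,\gamma\log g\Bigr).
\]
As $3(g-1)\le6(g-2)$, the theorem follows.
\end{proof}

\begin{corollary}
If $X_{\bar K}$ is not a double cover of a curve of genus less than $(g-1)/6$, then
\[
\omega^2(X)>\frac{24(g-1)}{5g+1}\Bigl(h(X)-\frac{g-1}2\log g\Bigr).
\]
If $g\ge7$ and $X_{\bar K}$ is not hyperelliptic, then $\omega^2(X)>4h(X)-12\log g$.
\end{corollary}

\begin{proof}
The first claim is the case $\gamma=(g-1)/6$. By Lemma~\ref{xiao}, Theorem~\ref{weights} stays true when $\gamma(C)$ is replaced by a smaller positive number. Hence so does the proof above. For the second claim, take this number to be $1$.
\end{proof}

\begin{remark}\label{error}
The term $3\gamma\log g$ comes only from the last term of \eqref{bc}. It would disappear if tensor products of semistable Hermitian vector bundles were always semistable, which is the problem studied in \cite{BC}. That paper proves this when the product of the ranks is at most $9$. So $\omega^2(X)>3h(X)$ for every smooth plane quartic.
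\end{remark}

\begin{corollary}\label{geom}
Let $f$ be a relatively minimal fibration of genus $g\ge2$ from a smooth projective complex surface to a curve. Let $\gamma$ be the invariant of its geometric generic fiber. Then
\[
(\omega_f^2)\ge\frac{4(g-1)}{g-\gamma}\deg f_*\omega_f .
\]
\end{corollary}

\begin{proof}
For $\gamma=0$, see \cite{CH,Xi}. Otherwise, use the Harder--Narasimhan filtration of $f_*\omega_f$. Tensor products of semistable bundles are semistable here, so for $N\ge2$,
\[
w_N\le\deg f_*\omega_f^N=\tbinom N2(\omega_f^2)+\deg f_*\omega_f .
\]
Hence $w_2\le(\omega_f^2)+w_1$ and $w_\infty\le(\omega_f^2)$. Apply Theorem~\ref{weights}.
\end{proof}

\section{Sharpness of the coefficient}

\begin{theorem}\label{sharp}
Let $g\ge2$. Suppose that $\gamma$ is an integer with $0\le\gamma\le(g-1)/6$, or that $\gamma=(g-1)/6$ and $g\not\equiv2\pmod3$. Then there are stable curves $X_i$ of genus $g$ over rings of integers of number fields, all with invariant $\gamma$, such that
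\[
h(X_i)\to\infty\qquad\text{and}\qquad\frac{\omega^2(X_i)}{h(X_i)}\to\frac{4(g-1)}{g-\gamma}.
\]
\end{theorem}

We obtain the $X_i$ as fibers of a family, by means of the following lemma.

\begin{lemma}\label{special}
Let $f:\cC\to B$ be a stable curve with smooth generic fiber over a smooth projective curve over $\bar\QQ$. Suppose that $\deg f_*\omega_f>0$. Let $X_b$ be the stable model of a smooth fiber. As the height of $b\in B(\bar\QQ)$ tends to infinity, we have $h(X_b)\to\infty$ and
\[
\limsup\frac{\omega^2(X_b)}{h(X_b)}\le\frac{(\omega_f^2)}{\deg f_*\omega_f}.
\]
\end{lemma}

\begin{proof}
The stack of stable curves is proper over $\mathbb Z$. So, after a finite cover of $B$, the family extends to a stable curve over a projective integral model of $B$. Let $h_B$ be a Weil height of degree one on $B$. The Hodge metric has logarithmic singularities, so by \cite{Fa},
\[
h(X_b)=(\deg f_*\omega_f+o(1))\,h_B(b).
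\]

Choose a smooth metric $\Phi_0$ on $\omega_f$ whose curvature is semipositive on the fibers. For instance, take one coming from a relative tricanonical embedding. Deligne's metric for $\Phi_0$ is continuous on $B(\CC)$ \cite{Mo3}. Hence the normalized self-intersection of $(\omega_{X_b},\Phi_0)$ is $((\omega_f^2)+o(1))\,h_B(b)$.

On the fibers, the sup norm of a holomorphic form for $\Phi_0$ is at most a fixed multiple of its $L^2$-norm. To see this near a singular fiber, integrate only over one small disc in the smooth part of each component. It follows that $\Phi_{can}\ge c\,\Phi_0$ for a constant $c>0$. Both curvatures are semipositive on the fibers. So $\omega^2(X_b)$ exceeds the self-intersection for $\Phi_0$ by at most a constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
By Theorem~\ref{arith} and Lemma~\ref{special}, it suffices to find a stable family over $\PP^1$ of slope $4n/(g-\gamma)$ whose smooth fibers have invariant $\gamma$.

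First let $\gamma$ be an integer. We use the standard double covers (cf.\ \cite{CS}). Take a curve $Y$ of genus $\gamma$ and a line bundle $L$ on $Y$ of degree $g+1-2\gamma$. Since $\deg L^2\ge2\gamma+2$, the members of $|L^2|$ with a triple point have codimension $2$. So a general divisor of class $L^2\boxtimes\OO(2)$ on $Y\times\PP^1$ meets each fiber with multiplicities at most $2$.

The double cover branched along this divisor has nodal fibers of genus $g$. Its relative dualizing sheaf is the pull-back of $(\omega_Y\otimes L)\boxtimes\OO(1)$, so the fibers are stable. We find
\[
(\omega_f^2)=4n,\qquad f_*\omega_f=\OO(1)^{g-\gamma}\oplus\OO^\gamma .
\]
By the Castelnuovo--Severi inequality, no smooth fiber has an involution with quotient of smaller genus.

Now let $\gamma=n/6$. Put $N=g+1$ if $g\equiv0\pmod3$, and $N=g+2$ if $g\equiv1\pmod3$. In the total space of $\OO(3)\oplus\OO(N)$ over $\PP^1$, consider the surface
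\[
y^3=x^N+ax+by+c,
\]
where $a,b,c$ are general binary forms of degrees $3N-3$, $2N$, $3N$. Complete it to a normal triple cover $\cC$ of the Hirzebruch surface $\mathbb F_3$ with fiber coordinate $x$. Let $D$ be the pull-back of the section $x=\infty$, so that $(D^2)=-9$.

The family $f:\cC\to\PP^1$ is smooth along $D$ and has genus $g$. A singular point of a fiber is a node unless $xy=0$ there. That would force $ab=0$, and for general $c$ the fibers over the zeros of $ab$ are smooth. The form $dx/(3y^2-b)$ shows that
\[
\omega_f\equiv(2N-3)F+\tfrac{2n}3D,
\]
where $F$ is a fiber. So the fibers are stable, and $(\omega_f^2)=4n(2N-g-2)$.

The forms $x^{i-1}y^{j-1}dx/(3y^2-b)$, with $i,j\ge1$ and $3i+Nj<3N$, give a basis of the regular differentials on every fiber. Hence
\[
\deg f_*\omega_f=\sum_{i,j}(3N-3i-Nj)=\frac{(2N-g-2)(5g+1)}6 .
\]
The slope is $24n/(5g+1)=4n/(g-\gamma)$. The smooth fibers are trigonal. By the Castelnuovo--Severi inequality, their quotients by involutions have genus at least $(g-2)/2\ge n/6$. So their invariant is $n/6$.
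\end{proof}

\begin{thebibliography}{ACGH}

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of Algebraic Curves I}, Springer, 1985.

\bibitem[Bo]{Bo} J.-B. Bost, \emph{Semi-stability and heights of cycles}, Invent. Math. 118 (1994), 223--253.

\bibitem[BC]{BC} J.-B. Bost and H. Chen, \emph{Concerning the semistability of tensor products in Arakelov geometry}, J. Math. Pures Appl. 99 (2013); arXiv:1203.0216.

\bibitem[CH]{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. 21 (1988), 455--475.

\bibitem[CS]{CS} M. Cornalba and L. Stoppino, \emph{A sharp bound for the slope of double cover fibrations}, Michigan Math. J. 56 (2008); arXiv:math/0510144.

\bibitem[De]{De} P. Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987), 93--177.

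\bibitem[Fa]{Fa} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.

\bibitem[GS]{GS} H. Gillet and C. Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992), 473--543.

\bibitem[Ko1]{Ko1} K. Konno, \emph{Non-hyperelliptic fibrations of small genus and certain irregular canonical surfaces}, Ann. Scuola Norm. Sup. Pisa 20 (1993), 575--595.

\bibitem[Ko2]{Ko2} K. Konno, \emph{A lower bound of the slope of trigonal fibrations}, Internat. J. Math. 7 (1996), 19--27.

\bibitem[LZ1]{LZ1} X. Lu and K. Zuo, \emph{On the gonality and the slope of a fibered surface}, Adv. Math. 324 (2018), 336--354.

\bibitem[LZ2]{LZ2} X. Lu and K. Zuo, \emph{On the slope conjecture of Barja and Stoppino for fibred surfaces}, Ann. Sc. Norm. Super. Pisa 19 (2019), 1025--1064.

\bibitem[Mo1]{Mo1} A. Moriwaki, \emph{Faltings modular height and self-intersection of dualizing sheaf}, arXiv:alg-geom/9402013.

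\bibitem[Mo2]{Mo2} A. Moriwaki, \emph{Bogomolov conjecture over function fields for stable curves with only irreducible fibers}, arXiv:alg-geom/9505003.

\bibitem[Mo3]{Mo3} A. Moriwaki, \emph{The continuity of Deligne's pairing}, Internat. Math. Res. Notices (1999), 1057--1066.

\bibitem[Mu]{Mu} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977), 39--110.

\bibitem[St]{St} Z. Stankova-Frenkel, \emph{Moduli of trigonal curves}, J. Algebraic Geom. 9 (2000); arXiv:alg-geom/9710015.

\bibitem[Xi]{Xi} G. Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. 276 (1987), 449--466.

\bibitem[Zh1]{Zh1} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995), 187--221.

\bibitem[Zh2]{Zh2} S. Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996), 77--105.

\end{thebibliography}
\end{document}
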